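\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cS}{\mathcal S}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}\newcommand{\cR}{\mathcal R}\newcommand{\cE}{\mathcal E}
\newcommand{\T}{\mathbb T}\newcommand{\I}{\mathbb I}
\newcommand{\bs}{\mathbf s}\newcommand{\bE}{\mathbf E}\newcommand{\bc}{\mathbf c}\newcommand{\bL}{\mathbf L}
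\newcommand{\bxi}{\boldsymbol\xi}\newcommand{\fa}{\mathfrak a}\newcommand{\fP}{\mathfrak P}\newcommand{\fg}{\mathfrak g}
\newcommand{\tp}{{}^{\rm t}\!}\newcommand{\ot}{\otimes}\newcommand{\hot}{\widehat\otimes}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\As}{As}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ur}{ur}

\title[Eisenstein congruences and Asai $L$-functions]{Eisenstein congruences in arbitrary genus and the main conjecture for Asai $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the $p$-adic Asai $L$-function of an ordinary Hilbert newform over a real quadratic field divides the characteristic ideal of the cyclotomic Selmer group, up to powers of $p$. With the Euler system bound of Grossi, Loeffler and Zerbes, this gives the main conjecture after inverting $p$. The proof rests on a lower bound for Selmer groups of Siegel cusp forms of arbitrary genus, which we apply to Yoshida lifts and to their analogues in large genus.
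\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Congruences among automorphic forms are the main source of lower bounds for Selmer groups. Hsieh and Namikawa \cite{HN} expressed the Petersson norm of a Yoshida lift through an Asai $L$-value, as a step towards the Bloch--Kato conjecture for Asai representations. Here we prove, up to powers of $p$, the lower bound that the cyclotomic main conjecture predicts for the Asai representation of a Hilbert modular form over a real quadratic field. We deduce it from a theorem on standard $L$-functions of Siegel cusp forms of any genus.

The statements require some notation. Fix an odd prime $p$ and an isomorphism $\overline\Q_p\simeq\C$. Let $\cO$ be the ring of integers of a large finite extension $L$ of $\Q_p$, and let $\Lambda$ be any of the $p-1$ local factors of $\cO[[\Z_p^\times]]$. Let $F$ be a real quadratic field in which $p$ splits. Let $\pi$ be the unitary cuspidal representation of $\GL_2(\A_F)$ generated by a newform of weight $(2k_1+2,2k_2+2)$, where $k_1,k_2\in\frac12\Z_{\ge0}$ and $k_1-k_2$ is a positive integer. We assume:
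\begin{itemize}
\item[(H)] $\pi$ has no complex multiplication, it is unramified and ordinary at both primes above $p$, and the restriction of its central character to $\A^\times$ is the square of a Dirichlet character.
\end{itemize}
The last condition holds for forms on ${\rm PGL}_2$ and for their twists. Let $V$ be the four-dimensional Asai representation of $\pi$, let $X(V)$ be the dual of its Greenberg Selmer group over $\Lambda$ (\S\ref{SS:Sel}), and let $L_p(\As^+(\pi))\in\Lambda[1/p]$ be the $p$-adic $L$-function of Grossi, Loeffler and Zerbes \cite{GLZ1}. The characteristic ideal of a non-torsion module is taken to be zero.

\begin{thma}
Assume {\rm (H)}. Then $L_p(\As^+(\pi))$ divides the characteristic ideal of $X(V)$ in $\Lambda[1/p]$.
\end{thma}

There is no condition on the tame level or on the residual representation. The opposite divisibility is proved in \cite[Theorem A]{GLZ2} with the Asai--Flach Euler system. That theorem assumes in addition a big image condition, and that the Asai Euler polynomial at $p$ vanishes at no integral power of $p$. We thus obtain the main conjecture.

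\begin{corb}
If $\pi$ satisfies {\rm (H)} and the hypotheses of \cite[Theorem A]{GLZ2}, then $X(V)$ is torsion and
\[\operatorname{char}X(V)=\bigl(L_p(\As^+(\pi))\bigr)\quad\text{in }\Lambda[1/p].\]
\end{corb}

\begin{Remark}
(i) Yoshida lifts were used to construct Selmer classes in \cite{BDSP}, \cite{AK} and \cite{HP}. These works concern $F=\Q\oplus\Q$ and the near-central value. We know of no earlier divisibility in the direction of Theorem A for a real quadratic field.

(ii) Our method says nothing about $\mu$-invariants.

(iii) We use Arthur's classification \cite{Art} for $\Sp_{2n}$, so our results depend on the same foundations as that book.
\end{Remark}

We turn to Siegel modular forms. Let $\bs:\Z_p^\times\to\Lambda^\times$ be the tautological character. A \emph{point} is a maximal ideal $P$ of $\Lambda[1/p]$, and its \emph{weight} is $s(P)=\log\bs_P(1+p)/\log(1+p)$. Let $l_1\ge\dots\ge l_n>n$. We call a cuspidal representation $\sigma$ of $\Sp_{2n}(\A)$ \emph{ordinary of weight} $(l_i)$ if $\sigma_\infty$ is the holomorphic discrete series of this weight, and $\sigma_p$ is tempered and unramified with Satake parameters $1,\alpha_i^{\pm1}$ such that $\ord_p\alpha_i=i-l_i$. Let $\rho_\sigma$ be its Galois representation of dimension $2n+1$. Let $\chi$ be a Dirichlet character with
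\begin{equation}\label{E:parity}\chi(-1)\,\bs(-1)=(-1)^n,\end{equation}
and let $S$ be a finite set of primes with $2\in S$ and $p\notin S$, outside which $\sigma$ and $\chi$ are unramified. Denote by $L_p^S(\sigma\ot\chi)$ the $p$-adic standard $L$-function of Z.~Liu \cite{Liu}, and by $X^S$ the dual Selmer group with no condition at $S$.

\begin{thmc}
Let $\sigma$ be ordinary, of any genus $n\ge1$. For every point $P$ whose weight is not a positive integer,
\[\ord_PL_p^S(\sigma\ot\chi)\le\len_PX^S(\rho_\sigma\ot\chi)+c(P).\]
The integer $c(P)$, defined in \eqref{E:c}, is independent of $n$ and $\sigma$. If the real abelian field cut out by $\chi^2$ over $\Q(\mu_p)^+$ has Iwasawa $\lambda$-invariant zero, then $c(P)=0$ unless $2s(P)$ is a positive integer.
\end{thmc}

\begin{Remark}
(i) Greenberg's conjecture predicts that this $\lambda$-invariant always vanishes. It does if $\chi^2=1$ and $p<2^{31}$ \cite{HHO}.

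(ii) By \cite{NT} and \cite{Art}, Theorem C covers all even symmetric powers of a non-CM $p$-ordinary newform of weight at least two, trivial character and level prime to $p$.

(iii) The method of Eisenstein congruences goes back to Ribet \cite{Rib} and Mazur--Wiles \cite{MW}. Klingen Eisenstein series were used by Urban \cite{Urb} for $n=1$, and in \cite{SU}, \cite{Hsi}, \cite{Wan} on unitary groups in at most four variables. For $n=2$, the value at $s=1$ is studied in \cite{Zha}.
\end{Remark}

The usual obstacle is to show that the Eisenstein series on $\Sp_{2n+2}$ does not vanish at a zero $P$ of its constant term. In small rank this is deduced from the non-vanishing modulo $p$ of other $L$-values, which is not available here. Instead we induce from $\GL_N\times\Sp_{2n}$ to $\Sp_{2n+2N}$, and show that the resulting series is non-zero at $P$ for some large $N$. The reason is that its Fourier coefficients pair $\sigma$ with theta series of high rank, and these nearly exhaust the functions on the Igusa tower. Going up a tower until a lift becomes non-zero is an idea borrowed from Rallis \cite{Ral}.

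This series need not be congruent to a cusp form. It is congruent to a form vanishing on the boundary strata of genus at most $n$. That is enough for Ribet's argument, because one particular character among the $2N$ in its Galois representation cannot split off from such a form. The other characters contribute only abelian Selmer groups, which account for $c(P)$. Since $c(P)$ does not grow with the genus, we can remove it in the Asai case: we lift $d$ members of a Hida family to one form of genus $2d$, and let $d$ tend to infinity.

The plan is the following. After the preliminaries of \S\ref{S:not}, we construct the Eisenstein families in \S\ref{S:Eis}, adapting the Eisenstein measure of \cite{Liu}. Theorem C is proved in \S\ref{S:cong}, with the Hida theory of Liu and Rosso \cite{LR} and the matrix algebras of Bella\"iche and Chenevier \cite{BC}. Theorem A is proved in \S\ref{S:Yos}. The non-vanishing of the Eisenstein family, stated as Proposition \ref{P:nonvan}, is established in \S\ref{S:nonvan}.

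\section{Notation and definitions}\label{S:not}
\subsection{Basic notation}
Let $\varpi$ be a uniformizer of $\cO$. We enlarge $L$ without comment whenever finitely many further elements are needed; in particular, points are $L$-rational. Put $\Q_S=\prod_{\ell\in S}\Q_\ell$ and $\Z_S=\prod_{\ell\in S}\Z_\ell$, and let $\psi_S$ be the standard additive character of $\Q_S$. A \emph{level} is a multiple $M$ of $8$ and of the conductor of $\chi$ whose set of prime factors is $S$.

Let $\cG$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{p,\infty\}$, and let $G_p=\Gal(\overline\Q_p/\Q_p)$. Frobenius elements are arithmetic. Galois representations are normalized so that their Frobenius eigenvalues are the Satake parameters. Let $\epsilon$ be the cyclotomic character, and $\ur(u)$ the unramified character of $G_p$ sending Frobenius to $u$. We write $\epsilon^{\bs}=\bs\circ\epsilon$ and
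\[\eta_j=\chi^{-1}\epsilon^{\bs-j}:\cG\to\Lambda^\times\qquad(j\ge1).\]
The identity character of $\Z_p^\times$ is denoted by $z$.

\subsection{$p$-adic $L$-functions}\label{SS:Lp}
Let $\Pi$ be an isobaric representation of $\GL_m(\A)$, unramified outside $S$. We write $L^S$ for $L$-functions without the factors at $S\cup\{\infty\}$, and $\fg$ for Gauss sums. For a Dirichlet character $\nu$ of conductor $p^c>1$, put
\[\cE(\Pi,\nu)=\prod_{\alpha}\fg(\nu)^{-1}(p/\alpha)^c,\]
where $\alpha$ runs over the Satake parameters of $\Pi_p$ with $\ord_p\alpha\le0$. We denote by $L_p^S(\Pi)$ an element of $\Lambda[1/p]$ whose value at almost every point of the form $\bs=z\nu^{-1}$ is
\[C\cdot\cE(\Pi,\nu)\,L^S(1,\Pi\ot\nu),\]
for a constant $C\ne0$. When it exists, it is unique up to a scalar and multiplicative in $\Pi$. For $\sigma\ot\chi$ we use the transfer of $\sigma$ to $\GL_{2n+1}$. The function $L_p(\As^+(\pi))$ of \cite[Theorem C]{GLZ1} satisfies this formula with the Euler factors at $S$ restored.

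For a primitive character $\xi$ of conductor $f$ and $m\ge1$ with $\xi(-1)=(-1)^m$, the functional equation gives
\begin{equation}\label{E:KL}
\zeta^S(m,\xi):=\frac{\Gamma(m)}{(2\pi i)^m}L^S(m,\xi)=\pm\frac{\fg(\xi)}{2f^{m}}\Bigl\{L(1-m,\xi^{-1})\prod_{\ell\in S}(1-\xi(\ell)\ell^{-m})\Bigr\}.
\end{equation}
For $m$ in a class modulo $p-1$, the expression in braces is congruent modulo $p^{m-1}$ to the value of an integral Iwasawa function. Indeed, the possible pole of the Kubota--Leopoldt function is cancelled by the Euler factor at $2$. In particular $L_p^S(\xi)$ exists if $\xi$ is unramified outside $S$ and $\xi(-1)=\bs(-1)$. Let $Z_j\in\Lambda$ be the element which approximates $\zeta^S(2s-2j,\chi^2)$ in this way at $\bs=z^s$.

\subsection{Selmer groups}\label{SS:Sel}
Let $W$ be a representation of $\cG$ over $L$ with a $G_p$-stable subspace $W^+$. For ordinary representations, $W^+$ is the part whose graded pieces have inertia acting by positive powers of $\epsilon$. For characters we always take $W^+=0$. Choose a stable lattice $W_0$, and put $\cA=W_0\ot\Lambda^\vee(\epsilon^{1-\bs})$, where $\vee$ is the Pontryagin dual. Define
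\[X^S(W)=\ker\bigl(H^1(\cG,\cA)\to H^1(G_p,\cA/\cA^+)\bigr)^\vee.\]
The quotient $X(W)$ is obtained by also requiring the classes to be unramified at $S$.

Let $K_\infty$ be the field cut out by $\chi^2$ over $\Q(\mu_{p^\infty})^+$. Let $Y$ be the Galois group of its maximal abelian pro-$p$ extension unramified outside $S$, tensored with $L$. It is finite-dimensional by Iwasawa's theorem, since $p\notin S$ and $K_\infty$ has finitely many places above $S$. For the same reason $X^S(\xi)$ is torsion for a Dirichlet character $\xi$. Put
\begin{equation}\label{E:c}
c(P)=\sum_{j\ge1\text{ odd}}\dim Y\bigl[(\eta_1\eta_j)^{-1}\bmod P\bigr]\le\dim Y,
\end{equation}
where the brackets denote generalized eigenspaces for $\Gal(K_\infty/\Q)$. It vanishes outside a countable set of points. If the $\lambda$-invariant of $K_\infty$ is zero, then $Y$ is spanned by tame inertia groups, so an open subgroup acts on it through $\epsilon$. In that case the $j$-th term vanishes unless $2s(P)=j$. This proves the last assertion of Theorem C.

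Put $A_e=\Lambda_P/P^e$. For a representation $U$ of $\cG$ over $A_e$ with a $G_p$-stable summand $U^+$, let ${\rm sel}_e(U)$ be the $L$-dimension of the kernel of $H^1(\cG,U)\to H^1(G_p,U/U^+)$.

\begin{lm}\label{L:sel}
Suppose that $s(P)\notin\Z_{>0}$.
\begin{enumerate}
\item If $\eta_1\bmod P$ is not a constituent of $W$, then ${\rm sel}_e(W\ot\eta_1^{-1})\le\len_PX^S(W\ot\chi)$.
\item ${\rm sel}_e(\eta_j\eta_1^{-1})=0$ for $j\ge2$.
\item $\sum_{j\text{ odd}}{\rm sel}_e(\eta_j^{-1}\eta_1^{-1})\le c(P)$.
\item ${\rm sel}_e(\eta_{2j}^{-1}\eta_1^{-1})\le\ord_PZ_j$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) Let $J=\Lambda\cap P^e$, and form $\cA$ from $W\ot\chi$. As $\Lambda/J$ is Gorenstein, $\cA[J]$ is the quotient of $W\ot A_e(\eta_1^{-1})$ by a lattice. So its Selmer group has $\cO$-corank at least ${\rm sel}_e$. The map $H^1(\cG,\cA[J])\to H^1(\cG,\cA)$ has finite kernel, because $H^0(\cG,\cA)^\vee$ is not supported at $P$.

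(2) The character is $\epsilon^{1-j}$, and $H^1(\Q_\ell,\Q_p(1-j))=0$ for $\ell\ne p$. By Poitou--Tate duality, the locally trivial classes are dual to a subspace of $H^2(\cG,\Q_p(j))$, which vanishes by \cite{Sou}.

(3) These characters are distinct and non-trivial modulo $P$. Restriction to $K_\infty$ is therefore injective, and embeds the classes into $\Hom_{\Gal(K_\infty/\Q)}(Y,A_e(\eta_j^{-1}\eta_1^{-1}))$. The module $A_e(\eta_j^{-1}\eta_1^{-1})$ is uniserial, so the dimension is at most the $j$-th term of \eqref{E:c}.

(4) The character $\chi^2\epsilon^{1+2j-2\bs}$ is odd. By the argument of (3) and the main conjecture \cite{MW}, the dimension of the everywhere unramified classes is at most the order at $P$ of the Kubota--Leopoldt factor of $Z_j$. This factor has no pole at $P$, as $s(P)\ne j$. For $\ell\in S$, the Frobenius invariants in the $H^1$ of inertia have dimension at most the order of the Euler factor of $Z_j$ at $\ell$.
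\end{proof}

\subsection{$p$-adic Siegel modular forms}\label{SS:V}
The Igusa tower of genus $g$ and level $M$ is a $\GL_g(\Z_p)$-cover of the ordinary locus of a toroidal compactification of the connected Siegel variety of principal level $M$. Let $\cV_g(M)$ be the $p$-adically completed $\cO$-algebra of functions on it. We write $\cF=\sum_{\beta\ge0}a(\beta,\cF)q^\beta$ for $q$-expansions, and $\cF|\gamma$ for the action of $\gamma\in\GL_g(\Z_p)$. We use the following standard facts (see \cite{FC}, \cite{Hid}, \cite{Liu}, \cite{LR}).
\begin{itemize}
\item[(V1)] The tower is irreducible, and the $q$-expansion map is injective on $\cV_g(M)/\varpi$. A scalar form of weight $k$ with coefficients in $\cO$ lies in $\cV_g(M)$ and satisfies $\cF|\gamma=\det(\gamma)^k\cF$. As the prime-to-$p$ level varies, $\Sp_{2g}(\A^{p\infty})$ acts and commutes with $\GL_g(\Z_p)$.
\item[(V2)] A \emph{translate} of $\cF$ is its image under an element of $\Sp_{2g}(\Z_S)\times\GL_g(\Z_p)$. For $\gamma\in\SL_g(\Z)$, the series $\sum a(\gamma\beta\,\tp\gamma,\cF)q^\beta$ is a translate. The form $\cF$ vanishes on the boundary strata of genus $\le r$ if and only if all coefficients of rank $\le r$ of all its translates vanish.
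\item[(V3)] For continuous $\Phi:\Sym_g(\Z_p)\to\cO$, the series $\theta_\Phi\cF=\sum\Phi(\beta)a(\beta,\cF)q^\beta$ lies in $\cV_g(M)$. The operator $\theta_\Phi$ commutes with $\Sp_{2g}(\A^{p\infty})$, and $(\theta_\Phi\cF)|\gamma=\theta_{\Phi(\gamma\,\cdot\,\tp\gamma)}(\cF|\gamma)$. For polynomial $\Phi$ these are the $p$-adic differential operators; the general case follows by uniform approximation.
\item[(V4)] Restriction to products gives an equivariant map $\cV_{n+g}(M)\to\cV_n(M)\hot\cV_g(M)$.
\end{itemize}

\subsection{Hecke operators at $p$}\label{SS:Up}
Let $g=n+N$ with $N\ge0$. Let $Q\subset\GL_g$ be the lower triangular parabolic with blocks $(1,\dots,1,N)$, and $SQ$ the subgroup where each diagonal block has determinant one. (The papers \cite{Liu}, \cite{LR} use the transposed convention.) Let $\tau=(\tau_1,\dots,\tau_n)$ and $\kappa$ be continuous characters of $\Z_p^\times$. A form has \emph{weight} $(\tau,\kappa)$ if $Q(\Z_p)$ acts on it through these characters, evaluated on the determinants of the blocks.

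A classical form of weight $l_1\ge\dots\ge l_{n+1}=\dots=l_g$ and parahoric level $Q$ at $p$ gives such a form, through its highest weight coordinate. The normalized Hecke operators $U_1,\dots,U_g$ commute, and
\begin{equation}\label{E:U}
a(\beta,U_i\cF)=\sum_{D}a(D\beta\,\tp D,\langle D\rangle\cF),\qquad D\in SQ(\Z)\backslash SQ(\Z)\diag(p1_i,1_{g-i})SQ(\Z).
\end{equation}
Here $\langle D\rangle\in\Sp_{2g}(\Z/M)$ is trivial if $D\equiv1\bmod M$. If $p^a\equiv1\bmod M$, all representatives occurring in $U_i^a$ can be chosen $\equiv1\bmod M$. In a representation with Satake parameters $1,\alpha_i^{\pm1}$, suitably labelled, put $u_i=p^{l_i-i}\alpha_i$. The eigenvalues are then
\begin{equation}\label{E:Sat}
U_i=u_1\cdots u_i\quad(i\le n),\qquad U_{n+j}=U_n\,p^{-j(j-1)/2}\,{\rm s}_j(u_{n+1},pu_{n+2},\dots,p^{N-1}u_g),
\end{equation}
where ${\rm s}_j$ is the $j$-th elementary symmetric function.

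For $N=0$ write $B=Q(\Z_p)$, and let $\cS_\tau(M)\subset\cV_n(M)$ be the module of cusp forms of weight $\tau$. Its ordinary part is finite free over $\cO$ \cite{Hid}.

\begin{defn}
An \emph{eigenfunctional} is a non-zero $\cO$-linear map $\lambda:\cS_\tau(M)\to\cO$ which is an eigenvector for the spherical Hecke algebras outside $S\cup\{p\}$, and satisfies $\lambda\circ U_i=u_1\cdots u_i\,\lambda$ with $u_i\in\cO^\times$. We extend $\lambda$ to all higher levels, with values in $L$, by averaging over the principal congruence subgroup $K(M)\subset\Sp_{2n}(\Z_S)$.
\end{defn}

\section{Klingen Eisenstein families}\label{S:Eis}
\subsection{The Siegel Eisenstein family}
Let $\kappa$ be the product of $\bs$ and a power of $z$, with $\kappa(-1)=\chi(-1)$. ``At $k$'' means at the point $\kappa=z^k$. Let $I_h$ be the module of smooth functions $f:\Sp_{2h}(\Q_S)\to\Lambda$ with
\[f\left(\begin{pmatrix}a&*\\0&\tp a^{-1}\end{pmatrix}y\right)=\chi_S(\det a)\,\kappa(|\det a|_S)\,f(y).\]
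For a Schwartz function $\Psi:\Sym_h(\Q_S)\to\cO$, let $f_\Psi\in I_h$ be supported on the big cell, with value $\Psi(y)$ at $\left(\begin{smallmatrix}0&-1\\1&y\end{smallmatrix}\right)$. The translates of these sections span $I_h$. Put $\widehat\Psi(\beta)=\int\Psi(y)\psi_S(-\tr\beta y)\,dy$.

For $k>h+1$, let $E_h(k,f)$ be the holomorphic Siegel Eisenstein series of weight $k$ attached to $f$ and to the spherical sections outside $S$, including at $p$. Normalize it by
\[E_h^*(k,f)=v_h(k)\,\zeta^S(k,\chi)\prod_{j=1}^{[h/2]}\zeta^S(2k-2j,\chi^2)\cdot E_h(k,f).\]
For a suitable $v_h(k)=v\cdot(\pm2^b)^k$ with $v\in\cO^\times$ and $b\in\Z$, the Fourier expansion is as follows \cite[\S\S13, 18]{Shi}. The coefficient $a(\beta,E_h^*(k,f_\Psi))$ vanishes unless $\beta\in\Sym_h(\Z[1/S])$ is positive definite, and then equals $\widehat\Psi(\beta)c_h(\beta,k,\chi)$, where
\begin{equation}\label{E:coef}
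c_h(\beta,k,\chi)=(\det\beta)^{k-\frac{h+1}2}\prod_{\ell\notin S}F_\ell(\beta,\chi(\ell)\ell^{-k})\cdot\begin{cases}1&h\text{ odd},\\ \zeta^S(k-\frac h2,\chi\chi_\beta)&h\text{ even}.\end{cases}
\end{equation}
Here $\chi_\beta$ is the character of $\Q(\sqrt{(-1)^{h/2}\det\beta})$, and $F_\ell(\beta,X)\in1+X\Z[X]$ is the polynomial part of the Siegel series.

\begin{prop}\label{P:Siegel}
There is a $\Lambda[\Sp_{2h}(\Q_S)]$-linear map $\bE_h:I_h\to\bigcup_M\cV_h(M)\hot\Lambda$ such that $\bE_h(f)$ at $k$ is congruent to $E_h^*(k,f)$ modulo $p^{k-h-1}$. We have $a(\beta,\bE_h(f_\Psi))=\widehat\Psi(\beta)\bc_h(\beta,\kappa)$ with $\bc_h(\beta,\kappa)\in\Lambda$. Moreover:
\begin{enumerate}
\item $\bc_h(D\beta\,\tp D,\kappa)=\bc_h(\beta,\kappa)$ if both indices are $p$-integral, $D\in\GL_h(\Z[1/p])$ and $\chi(\det D)=1$.
\item If $4\mid m$, then $\bc_{h+2m}(\beta\oplus\frac121_{2m},\kappa)=u\,\bc_h(\beta,\kappa z^{-m})$ for a unit $u$ independent of $\beta$.
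\item If $\kappa=z^n\bs$, the $N$-fold Siegel operator sends $\bE_{2n+N}(f)$ to a unit times $Z_1\cdots Z_{[N/2]}\,\bE_{2n}(f|_{\Sp_{4n}})$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $d=\ord_p\det\beta$ if $h$ is odd, and $d=2[\frac12\ord_p\det\beta]$ if $h$ is even. By \cite{Kat},
\[F_p(\beta,X)=\pm(p^{(h+1)/2}X)^d\,F_p(\beta,p^{-h-1}X^{-1}),\]
with a sign depending only on the class of $\beta$ over $\Q_p$. Hence
\[p^{d(k-\frac{h+1}2)}F_p(\beta,\chi(p)p^{-k})\equiv\pm\chi(p)^d\pmod{p^{k-h-1}}.\]
By \eqref{E:KL}, the rest of \eqref{E:coef} is a product of a constant unit, the $k$-th power of a rational $p$-adic unit, polynomials in $\ell^{-k}$, and, for even $h$, the expression in braces. This defines $\bc_h(\beta,\kappa)$. The substitution in (1) preserves $p^{-d}\det\beta$, $\chi_\beta$, $\pm\chi(p)^d$ and all $F_\ell$ with $\ell\ne p$, which proves (1).

At each integer $k$, the series $\sum\widehat\Psi(\beta)\bc_h(\beta,\kappa)q^\beta$ is a uniform limit of classical forms of a fixed level $M$, so it lies in $\cV_h(M)$. By (V1), the quotient of the module of formal $q$-expansions by $\cV_h(M)$ is flat and $p$-adically complete. A power series with coefficients in this quotient and with infinitely many zeros vanishes. So the series lies in $\cV_h(M)\hot\Lambda$. We extend $\bE_h$ to $I_h$ by linearity and translation. The congruence is preserved and determines $\bE_h(f)$, so the extension is well defined.

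For $\ell\notin S$, the form $\frac121_{2m}$ is a sum of $m$ hyperbolic planes over $\Z_\ell$. The interpretation of Siegel series as local densities gives $F_\ell(\beta\oplus\frac121_{2m},X)=F_\ell(\beta,\ell^mX)$, and (2) follows from \eqref{E:coef}. Finally, the Siegel operator sends the convergent series $E_{2n+N}(k,f)$ to $E_{2n}(k,f|_{\Sp_{4n}})$. Comparing the normalizing factors gives (3).
\end{proof}

\subsection{The pullback}\label{SS:pull}
From now on we assume \eqref{E:parity}, put $\kappa=z^n\bs$, and fix an eigenfunctional $\lambda$ of weight $\tau$ and level $M$. For $N\ge0$ put $g=n+N$ and $h=n+g$. We write indices of size $h$ as
\[[\beta,x,T]=\begin{pmatrix}\beta&x/2\\ \tp x/2&T\end{pmatrix},\qquad\beta\in\Sym_n,\quad x\in{\rm M}_{n,g},\quad T\in\Sym_g.\]
The group $\Sp_{2n}\times\Sp_{2g}$ has a dense open orbit on the Lagrangian Grassmannian of $\Sp_{2h}$, consisting of the Lagrangians that meet the first summand trivially. Let $I_h^\circ\subset I_h$ consist of the sections supported over this orbit at every $\ell\in S$. Then $f_\Psi\in I_h^\circ$ if the off-diagonal block has rank $n$ at every $\ell\in S$ throughout the support of $\Psi$.

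Let $\cC_g$ be the set of continuous $\phi:{\rm M}_{n,g}(\Z_p)\to\Lambda$, supported on matrices of rank $n$ modulo $p$, such that
\[\phi(bx)=\prod_{i=1}^n(\tau_i\kappa^{-1})(b_{ii})\cdot\phi(x)\qquad(b\in B).\]
Let $\cU\subset\GL_g(\Z_p)$ be the group of upper unipotent matrices with lower right block $1_N$. Let $\phi_0\in\cC_g$ be supported on $B\,(1_n\ 0)\,\cU$ and equal to $1$ on $(1_n\ 0)\,\cU$. It depends only on the first $n$ columns. Define
\[R_T(f,\phi)=\sum_{\beta,x}\phi(x)\,a\bigl([\beta,x,T],\bE_h(f)\bigr)q^\beta,\qquad E(f,\phi)=\sum_T\lambda(R_T(f,\phi))\,q^T.\]
By (V3) and (V4), $\sum_TR_T(f,\phi)q^T$ lies in $\cV_n\hot\cV_g\hot\Lambda$ at some level, and has weight $\tau$ in the first variable. It is cuspidal in that variable by (V2), since $[\beta,x,T]\ge0$ and ${\rm rank}\,x=n$ force $\beta>0$. So $E(f,\phi)$ is defined and lies in $(\cV_g\hot\Lambda)[1/p]$. By (V3), $E(f,\phi_0)$ has weight $(\tau,\kappa)$. This is our Klingen Eisenstein family.

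\begin{lm}\label{L:p}
Let $f=f_\Psi$ and $E=E(f,\phi_0)$.
\begin{enumerate}
\item For every $\phi\in\cC_g$, the coefficients of $E(f,\phi)$ lie in the $\Lambda$-module generated by those of $E$.
\item For some $a\ge1$, $E$ is an eigenvector of $U_1^a,\dots,U_g^a$ with eigenvalues in $\cO^\times$. For $i\le n$ the eigenvalue is $(u_1\cdots u_i)^a$.
\end{enumerate}
\end{lm}
\begin{proof}
Put $b(T,\phi)=\lambda(R_T(f,\phi))$. By Proposition \ref{P:Siegel}(1), for a sufficiently divisible level $M'$ the coefficients of $\bE_h(f)$ extend to a function on $\Sym_h(\Z[1/Sp])$ invariant under all $D\in\GL_h(\Z[1/p])$ with $D\equiv1\bmod M'$. Choose $a$ with $p^a\equiv1\bmod M'$. All global matrices below are taken $\equiv1\bmod M'$. We extend the functions $\phi$ by zero to ${\rm M}_{n,g}(\Q_p)$.

Let $t=\diag(p^{a_1},\dots,p^{a_n})$, where $a_1\ge\dots\ge a_n\ge0$ are multiples of $a$. Let $U_t$ be the corresponding product of the $U_i$ in genus $n$, and $u_t$ its eigenvalue on $\lambda$. Let $\tilde t=\diag(t,\delta)$, where $\delta$ and $p^{a_n}\delta^{-1}$ lie in ${\rm M}_N(\Z)$. For $v\in\cU\cap\GL_g(\Z)$ put $Y_v=\tilde t\,\cU\tilde t^{-1}v^{-1}\subset\cU$. Let $\phi_v$ be the restriction of $\phi_0$ to $B(1_n\ 0)Y_v$.

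Let $B^u$ be the unipotent part of $B$. The representatives for $U_t$ are $D=t\nu$ with $\nu\in t^{-1}B^ut\backslash B^u$. We claim that
\[\sum_D\phi_v(Dx)=\phi_0(xv\tilde t).\]
Both sides vanish off the open Bruhat cell. On that cell write uniquely $x=\nu'd\,(1_n\ 0)\,y$ over $\Q_p$, with $\nu'$ lower unipotent, $d$ diagonal, and $y$ of the same shape as $\cU$. Each side is non-zero exactly when $\nu'\in B^u$, $td\in B$ and $y\in Y_v$, and both then equal $\prod_i(\tau_i\kappa^{-1})((td)_{ii})$. This proves the claim. By the invariance of the coefficients, it gives $U_tR_T(f,\phi_v)=R_{T'}(f,\phi_0)$ with $T'=\tp(v\tilde t)\,T\,v\tilde t$. Therefore
\begin{equation}\label{E:key}
u_t\,b(T,\phi_v)=b\bigl(\tp(v\tilde t)\,T\,v\tilde t,\ \phi_0\bigr).
\end{equation}

For $\delta=1$ and varying $t$, the sets $Y_v$ form a basis of the topology of $\cU$. So \eqref{E:key} and continuity prove (1) for $\phi$ supported on $B(1_n\ 0)\cU$. A general $\phi$ is a finite sum of right translates of such functions by elements of $\SL_g(\Z)$ congruent to $1$ modulo $M'$. These translations only change $T$. This proves (1).

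Now sum \eqref{E:key} over $v\in\cU/\tilde t\,\cU\tilde t^{-1}$. The left side becomes $u_t\,b(T,\phi_0)$. For $t=\diag(p^a1_i,1_{n-i})$ and $\delta=1$, the right side is $a(T,U_i^aE)$. The operator $U_{n+j}^a$ is a sum of $m_j^a$ such expressions with $t=p^a1_n$ and varying $\delta$, where $m_j$ is the number of $j$-dimensional subspaces of $\mathbf F_p^N$. Since $m_j\equiv1\bmod p$, we obtain (2).
\end{proof}

For $N=0$ we have $I_{2n}^\circ\simeq C_c^\infty(\Sp_{2n}(\Q_S),\Lambda)$, the two factors acting by left and right translation. The characteristic function of $K(M)$ corresponds, up to a unit, to $f^{\rm vol}=f_\Psi$, where $\Psi$ is the characteristic function of $-\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)+M\Sym_{2n}(\Z_S)$. Let
\[\fa(\lambda)\subset\Lambda[1/p]\]
be the ideal generated by the coefficients of $E(f^{\rm vol},\phi_0)$.

\begin{prop}\label{P:Kl}
Let $f\in I_h^\circ$ and $E=E(f,\phi_0)$.
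\begin{enumerate}
\item For $\ell\notin S\cup\{p\}$, $E$ is a Hecke eigenform at $\ell$. Its Satake parameters are those of $\lambda$ together with $\eta_j({\rm Frob}_\ell)^{\pm1}$ for $1\le j\le N$.
\item All coefficients of rank $\le n$ of all translates of $E$ lie in $Z_1\cdots Z_{[N/2]}\,\fa(\lambda)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $t$ be a spherical Hecke operator of $\Sp_{2g}(\Q_\ell)$. Specializing $N$ of its Satake variables to $\chi(\ell)\ell^{n+j-k}$, $1\le j\le N$, gives an operator $t_k$ of $\Sp_{2n}(\Q_\ell)$. On the open orbit, the spherical section $f_\ell$ of weight $k$ is a spherical vector in the unnormalized induction of $(\chi_\ell|\cdot|^k\circ\det)\ot C^\infty(\Sp_{2n}(\Q_\ell))$ from $\GL_N\times\Sp_{2n}$ to $\Sp_{2g}$. Thus $t$ acts through right convolution by $t_k$ on a bi-invariant function, and this equals left convolution. By density of the orbit, $t f_\ell=t_kf_\ell$ everywhere. This identity passes to $E_h^*(k,f)$, then to $\bE_h(f)$, and by (V3) and (V4) to $E$.

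(2) A translate of $E$ is a unit times $E(f',\phi)$, with $f'\in I_h^\circ$ and $\phi\in\cC_g$. By (V2) it suffices to treat $T=\diag(T',0)$ with $T'$ of size $n$. If $[\beta,x,T]\ge0$, the last $N$ columns of $x$ vanish. By Proposition \ref{P:Siegel}(3), $R_T(f',\phi)$ is then a unit times
\[Z_1\cdots Z_{[N/2]}\,R_{T'}(f'',\phi'),\]
where $f''=f'|_{\Sp_{4n}}\in I_{2n}^\circ$, and $\phi'(x)=\phi(x\ 0)$ lies in $\cC_n$. Averaging $f''$ over $K(M)$ in the first factor does not change $E(f'',\phi')$. After this, $f''$ is a $\Lambda[1/p]$-combination of translates of $f^{\rm vol}$ under the second factor. The coefficients of $E(f^{\rm vol},\phi')$ lie in $\fa(\lambda)$ by Lemma \ref{L:p}(1). By (V1), so do those of its images under $\Sp_{2n}(\Q_S)$.
\end{proof}

\subsection{The constant term and the non-vanishing}
If $\sigma$ is ordinary, then $\sigma_p$ is an irreducible principal series and contains an ordinary vector. So, for some level, there is an eigenfunctional of weight $\tau=(z^{l_i})$ with the eigenvalues of $\sigma$.

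\begin{prop}\label{P:Liu}
If $\lambda$ has the weight and the eigenvalues of an ordinary $\sigma$, then $L_p^S(\sigma\ot\chi)$ divides $\fa(\lambda)$.
\end{prop}
\begin{proof}
Let $N=0$. Remove from $\sum_TR_T(f^{\rm vol},\phi_0)q^T$ the terms with $p^2\nmid\beta$, which are killed by $U_n$. The remaining indices $\beta'=[\beta,x,T]$ are unimodular at $p$ and satisfy $\chi_{\beta'}(p)=1$. By \eqref{E:KL}, at $\bs=z\nu^{-1}$ with $\nu$ of conductor $p^c>1$, we have
\[\bc_{2n}(\beta',\kappa)=\pm\fg(\nu)^{-1}(p/\chi(p))^c\,\nu^{-1}(\det\beta')\,c_{2n}(\beta',n+1,\chi\nu).\]
Thus, up to a unit of $\Lambda[1/p]$, we obtain the Eisenstein measure of \cite{Liu}, which is built from the same section $f^{\rm vol}$ and the same product $\phi_0$ of characters of minors.

The doubling computation of \cite{Liu} states that the ordinary projection of this measure in both variables takes at $z\nu^{-1}$ the value
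\[\sum_{\sigma'}\cE(\sigma'\ot\chi,\nu)\,L^S(1,\sigma'\ot\chi\nu)\,\Omega_{\sigma'}.\]
Here $\sigma'$ runs over the classical cuspidal ordinary eigensystems of weight $(l_i)$ and level $M$. The tensor $\Omega_{\sigma'}$ lies in the $\sigma'$-eigenspace and does not depend on $\nu$, and $\Omega_\sigma\neq0$. (The hypothesis $\chi^2\ne1$ made there only serves to exclude a pole; see the introduction of \cite{LR}. Our measure has none.) Projection to $\Omega_\sigma$ gives $L_p^S(\sigma\ot\chi)$.

Now $E(f^{\rm vol},\phi_0)$ is already ordinary by Lemma \ref{L:p}(2), and $\lambda$ kills the other eigensystems. Hence $E(f^{\rm vol},\phi_0)$ is a unit times $L_p^S(\sigma\ot\chi)$ times a form with coefficients in $L$.
\end{proof}

The proof of the next proposition is postponed to \S\ref{S:nonvan}.

\begin{prop}\label{P:nonvan}
For every eigenfunctional $\lambda$ and every point $P$, there are $N\ge2$ and $f_\Psi\in I_h^\circ$ such that $E(f_\Psi,\phi_0)\not\equiv0\bmod P$.
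\end{prop}

\section{Eisenstein congruences and Selmer groups}\label{S:cong}
\subsection{Hida theory}
Fix $N\ge2$ and a level. Let $\Lambda_g$ be a local factor of the weight algebra $\cO[[(\Z_p^\times)^{n+1}]]$. For $0\le r<N$, Liu and Rosso \cite[\S1]{LR} construct a finite free $\Lambda_g$-module $\cM^r$ with two properties.
\begin{itemize}
\item For a weight $\Lambda_g\to A$, with $A$ finite flat over $\cO$, the module $\cM^r\ot A$ consists of the $A$-valued forms of that weight which are ordinary for $U_1\cdots U_nU_g$ and vanish on the strata of genus $<g-r$.
\item Restriction to certain boundary components of genus $g-r$ identifies $\cM^r/\cM^{r-1}$ with a sum of modules of ordinary cuspidal families. On forms that vanish at the other components of that genus, it commutes with the ordinary projectors.
\end{itemize}

Consider weights $l_1\gg\dots\gg l_n\gg l_{n+1}=\dots=l_g=k\gg0$. For a Zariski dense set of these, the ordinary cusp forms of each genus $g-r$ are classical \cite{Pil}. For such weights all specializations of $\cM^r$ are classical. Indeed, given classical ordinary cusp forms on the above components, convergent Klingen Eisenstein series provide a classical form with these boundary values which vanishes on the other components of genus $g-r$. Its ordinary projection has the same values, and we conclude by induction on $r$.

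The operators $U_i$ with $n<i<g$ also act on $\cM^{N-1}$. Indeed, formula \eqref{E:U} is independent of the weight, they preserve the classical specializations, and by (V1) the $q$-expansion map of $\cM^{N-1}$ is split injective. Let $\cM$ be the summand of $\cM^{N-1}$ on which all $U_i$ are invertible. Let $\T\subset{\rm End}_{\Lambda_g}\cM$ be generated by the $U_i$ and the spherical Hecke operators outside $S\cup\{p\}$. A \emph{classical point} of $\T$ is an eigensystem in one of the above weights.

Modulo $p$, the system \eqref{E:Sat} reads $U_i=u_1\cdots u_i$. By Hensel's lemma it has a unique solution $\mathbf u_1,\dots,\mathbf u_g\in\T^\times$. Let $\boldsymbol\tau_1,\dots,\boldsymbol\tau_g$ be the universal weight characters, the last $N$ being equal. Define characters of $G_p$ by
\[\bxi_i=(\boldsymbol\tau_i\circ\epsilon)\,\epsilon^{-i}\ur(\mathbf u_i^{-1}),\qquad\bxi_{g+1}=1,\qquad\bxi_{2g+2-i}=\bxi_i^{-1}\qquad(1\le i\le g).\]

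\begin{prop}\label{P:Gal}
The ring $\T$ is reduced, and its classical points are Zariski dense. There is a continuous pseudocharacter $\Tr:\cG\to\T$ of dimension $2g+1$ sending ${\rm Frob}_\ell$ to the sum of the Satake parameters. At each classical point $y$, it is the trace of a semisimple representation $\rho_y$ such that:
\begin{enumerate}
\item $\rho_y|_{G_p}$ is upper triangular with diagonal $(\bxi_1(y),\dots,\bxi_{2g+1}(y))$;
\item $\rho_y$ has no $\cG$-stable line on which $G_p$ acts through $\bxi_{n+1}(y)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Klingen's decomposition, the classical forms of our weight, of all levels, which vanish on the strata of genus $\le n$ form a direct sum of representations
\[{\rm Ind}\bigl((\omega|\cdot|^k\circ\det\nolimits_{\GL_r})\boxtimes\sigma'_f\bigr),\qquad0\le r<N.\]
Here the induction is unnormalized, $\omega$ is a Dirichlet character, and $\sigma'$ is holomorphic and cuspidal of genus $g-r$.

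Suppose that a summand contributes to $\cM$. By \eqref{E:Sat} and the Newton polygon, its parameters at $p$ can be ordered so that $\ord_p\alpha_i=i-l_i$. The corresponding unramified character is regular, so the $U_i$ act semisimply on this summand. The other Hecke operators act by scalars. Since $\cM$ is free, $\T$ embeds into $\prod_y\overline\Q_p$. This proves the first assertion.

A constituent at $p$ that contains an ordinary eigenvector embeds into a representation induced from an irreducible spherical representation of $\GL_1^n\times\GL_N$. By the valuations, no coroot outside this Levi takes the value $p^{\pm1}$. So the induced representation is irreducible \cite{Rod}, and the constituent is spherical. Hence $\sigma'_p$ and $\omega_p$ are unramified.

By \cite{Art}, $\sigma'$ transfers to an isobaric sum of twists of regular self-dual cuspidal representations. With \cite[Theorem 2.1.1]{BLGGT}, this gives $\rho_y$. It is crystalline at $p$, with Hodge--Tate weights $0,\pm(l_i-i)$ and Frobenius eigenvalues $1,\alpha_i^{\pm1}$. The Newton and Hodge polygons coincide and have distinct slopes, which gives (1). Chebotarev's theorem and the compactness of $\T$ give $\Tr$.

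On a line as in (2), $\cG$ would act by $\epsilon^{k-n-1}$ times a character of finite order. The $2r$ characters coming from $\GL_r$ have weights $\pm(k-j)$ with $j>g-r\ge n+1$. So the line would occur in the representation attached to $\sigma'$. Then $\sigma'_\ell$ would have a Satake parameter of absolute value $\ell^{k-n-1}$. But $\sigma'_\ell$ is unitary, so its parameters have absolute value at most $\ell^g$. This is a contradiction, as $k\gg0$.
\end{proof}

\subsection{The lower bound}
For an eigenfunctional $\lambda$, put $\xi_i=(\tau_i\circ\epsilon)\epsilon^{-i}\ur(u_i^{-1})$. The next theorem allows arbitrary $p$-adic weights $\tau$, which will be needed in \S\ref{S:Yos}.

\begin{thm}\label{T:main}
Let $\lambda$ be an eigenfunctional such that none of the $u_i$ and $u_iu_j^{\pm1}$ $(i\ne j)$ is a root of unity. Let $\rho$ be a semisimple representation of $\cG$ whose Frobenius eigenvalues are the Satake parameters of $\lambda$. Suppose that $\rho|_{G_p}$ has constituents $1,\xi_i^{\pm1}$, and has a subrepresentation $\rho^+$ with constituents $\xi_1,\dots,\xi_n$. If $s(P)\notin\Z_{>0}$, then
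\[\ord_P\fa(\lambda)\le\len_PX^S(\rho\ot\chi)+c(P).\]
\end{thm}
\begin{proof}
Modulo $P$, the characters $1,\eta_j^{\pm1}$ are pairwise distinct on inertia at $p$. Indeed, if $\eta_j\eta_{j'}$ were unramified, evaluation at $-1\in\Z_p^\times$ would show that $j+j'$ is even, and then $s(P)=(j+j')/2\in\Z_{>0}$. The other cases are clear. Evaluating on Frobenius lifts in $\ker\epsilon$, we find moreover that
\begin{equation}\label{E:dist}
1,\ \xi_i^{\pm1},\ \eta_j^{\pm1}\ \text{are pairwise distinct modulo $P$ over every finite unramified extension of }\Q_p.
\end{equation}

\emph{Step 1: the congruence.} Take $N$ and $E=E(f_\Psi,\phi_0)$ from Proposition \ref{P:nonvan}, and scale $E$ to be integral. Form $\cM$ and $\T$ at the level of $E$. Let $e\ge1$ be any integer with
\begin{equation}\label{E:e}
e\le\ord_P\fa(\lambda)+\sum_{j\le N/2}\ord_PZ_j.
\end{equation}
(If there is none, there is nothing to prove.) By Proposition \ref{P:Kl}(2), $E$ vanishes modulo $\Lambda\cap P^e$ on the strata of genus $\le n$. By Lemma \ref{L:p}(2) it therefore defines an element of the free $A_e$-module $\cM\ot_{\Lambda_g}A_e$, and this element is non-zero modulo $P$.

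The $U_i^a$ act on it by scalars in $\cO^\times$, so it is a sum of eigenvectors for the $U_i$. One of these is non-zero modulo $P$, and it gives a surjection $\T[1/p]\to A_e$. Let $A$ be the completion of $\T[1/p]$ at the resulting maximal ideal, and write $A_e=A/I$. The ring $A$ is reduced, since $\T$ is reduced and excellent. By Proposition \ref{P:Kl}(1),
\begin{equation}\label{E:red}
\Tr\equiv\tr\rho+\sum_{j=1}^N(\eta_j+\eta_j^{-1})\pmod I.
\end{equation}
So the residual characters $\bar\bxi_i$ are a permutation of $1,\xi_i^{\pm1},\eta_j^{\pm1}$ $(j\le N)$. By Lemma \ref{L:p}(2) and \eqref{E:dist}, $\bar\bxi_i=\xi_i$ for $i\le n$. Restriction to inertia then shows that $\bar\bxi_{n+1}=\eta_1\bmod P$.

\emph{Step 2: the matrix algebra.} Let $R=A[\cG]/\ker\Tr$. Choose $\gamma\in\cO[G_p]$ on which the $\bar\bxi_i$ take distinct values, and put
\[e_i=\prod_{j\ne i}\frac{\gamma-\bxi_j(\gamma)}{\bxi_i(\gamma)-\bxi_j(\gamma)}\in R.\]
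An element of $\T[\cG]$ killed by every $\rho_y$ lies in $\ker\Tr$. So Proposition \ref{P:Gal}(1) shows that the $e_i$ are orthogonal idempotents with sum $1$, and that
\begin{equation}\label{E:tri}
e_j\,x\,e_i=0\qquad(x\in G_p,\ j>i).
\end{equation}

Let $r_0=\eta_1,r_1,\dots,r_m$ be the representations over $A_e$ given by the $\eta_j^{\pm1}$ and the absolutely irreducible constituents of $\rho$. Their reductions are pairwise non-isomorphic by \eqref{E:dist}. Let $\mathbf e_j$ be the sum of those $e_i$ for which $\bar\bxi_i$ occurs in the reduction of $r_j$. In particular $\mathbf e_0=e_{n+1}$.

We use \cite[Theorems 1.4.4 and 1.5.5, Proposition 1.5.1, Lemma 1.8.2]{BC}, which give the following. There are finitely generated $A$-submodules $A_{ij}$ of the total ring of fractions $K$ of $A$ such that $R$ is an algebra of block matrices, with block $\mathbf e_iR\mathbf e_j$ consisting of the matrices with entries in $A_{ij}$. They satisfy
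\[A_{ii}=A,\qquad A_{ij}A_{jl}\subset A_{il},\qquad A_{ij}A_{ji}\subset I\quad(i\ne j),\]
the last inclusion coming from \eqref{E:red}. For $j\ge1$ put $B_j=A_{j0}/\sum_{l\ne0,j}A_{jl}A_{l0}$. Then there is an injection
\[\Hom_A(B_j,A_e)\hookrightarrow H^1(\cG,r_j\ot\eta_1^{-1}),\qquad\varphi\mapsto\bigl[x\mapsto\eta_1(x)^{-1}\varphi(\mathbf e_jx\,\mathbf e_0)\bigr].\]
These cocycles are continuous, because $\T[\cG]/\ker\Tr$ is a finite $\T$-module to which $\cG$ maps continuously.

By \eqref{E:tri}, on $G_p$ the cocycles take values in $\sum_{i\le n}e_ir_j$. This is zero if $r_j$ is one of the $\eta_l^{\pm1}$. Summed over the constituents of $\rho$, it is $\rho^+\ot A_e$. Lemma \ref{L:sel} now gives
\begin{equation}\label{E:upper}
\sum_{j\ge1}\len(B_j/IB_j)\le\len_PX^S(\rho\ot\chi)+c(P)+\sum_{j\le N/2}\ord_PZ_j.
\end{equation}

\emph{Step 3: the module $\sum_{j\ge1}A_{j0}$ is faithful.} If not, it vanishes at a minimal prime $\mathfrak q$ of $A$. Then $\Tr(x'(1-\mathbf e_0)x\,\mathbf e_0)\in\mathfrak q$ for all $x,x'\in\cG$. The prime of $\T$ below $\mathfrak q$ is minimal. So its component contains a classical point $y$ at which the $\bxi_i(\gamma)$ are distinct. As $\rho_y$ is semisimple, we get $\rho_y((1-\mathbf e_0)x\,\mathbf e_0)=0$ for all $x$. The image of $\mathbf e_0$ is then a stable line, contradicting Proposition \ref{P:Gal}(2).

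\emph{Step 4: Fitting ideals.} For $j\ge1$, let $b_j$ be a column of generators of $A_{j0}$, and let $C_{jj}$ be a square matrix of relations among their images in $B_j$. There are matrices $C_{jl}$ with entries in $A_{jl}$ such that $\sum_{l\ge1}C_{jl}b_l=0$. The determinant of the block matrix $(C_{jl})$ lies in $K$ and kills every $b_j$. By Step 3 it is zero.

Expand this determinant over permutations. The product of the entries along a cycle lies in $A$, and it lies in $I$ if the cycle meets two different blocks. Hence $\prod_j\det C_{jj}\in I$. Therefore $\prod_j\Fitt_A(B_j)\subset I$, which means that $\sum_j\len(B_j/IB_j)\ge e$. Combining this with \eqref{E:upper}, for every $e$ allowed by \eqref{E:e}, proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $\lambda$ with the eigenvalues of $\sigma$. Since $\sigma_p$ is tempered, $u_i$ has complex absolute value $p^{l_i-i}$, so the condition on roots of unity holds. The restriction $\rho_\sigma|_{G_p}$ has the required shape, as in Proposition \ref{P:Gal}(1). Now combine Theorem \ref{T:main} with Proposition \ref{P:Liu}.
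\end{proof}

\section{Yoshida lifts and the Asai main conjecture}\label{S:Yos}
\subsection{The Hida family}\label{SS:fam}
Let $\pi$ satisfy (H), and let $\chi_F$ be the quadratic character of $F$. Choose a square root $\chi$ of the restriction of the central character to $\A^\times$. Multiplying by a quadratic character, we arrange that $\chi$ is unramified at $p$ and that $\chi(-1)=\bs(-1)$. Then \eqref{E:parity} holds for all even $n$. Let $S$ contain $2$, the primes where $F$, $\pi$ or $\chi$ ramifies, and a further prime $\ell_0$ inert in $F$.

By \cite[Theorem D]{GLZ1}, $\pi$ lies in a $p$-adic family in which $k_1$ varies and $k_2$ is fixed. There is moreover a two-variable function whose classical specializations are non-zero multiples of the imprimitive $p$-adic Asai $L$-functions. We restrict to a small disc with ring $\I=\cO[[w]]$, where $w=0$ corresponds to $\pi$. The classical points $w$ accumulate at $0$. They give forms $\pi_w$ of weight $(2k_w+2,2k_2+2)$, with the same level and central character as $\pi$, ordinary at both primes above $p$.

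The local factors at $S$ of the imprimitive Asai series are rational functions of $\ell^{-s}$ whose coefficients are polynomials in the Hecke eigenvalues. Dividing by them, we obtain a quotient $\bL$ of two elements of $\I\hot\Lambda$, neither vanishing identically at any classical $w$, such that
\[\bL(w)=L_p^S(\As^+(\pi_w))\quad\text{for all classical $w$, including $w=0$.}\]

As $\pi$ has no complex multiplication and $k_1\ne k_2$, the product of the Galois representations of $\pi$ and its conjugate has Zariski closure containing $\SL_2\times\SL_2$. So $V$ is absolutely irreducible. After shrinking the disc, the Asai representations form a free $\I$-module $\mathbb V$ with a $G_p$-stable summand $\mathbb V^+$, and all specializations $V_w$ are absolutely irreducible. On $G_p$, the constituents of $\mathbb V\ot\chi^{-1}$ are $\xi_1^{\pm1},\xi_2^{\pm1}$, where
\[\xi_1=\epsilon^{k_w+k_2+1}\ur(u_1^{-1}),\qquad\xi_2=\epsilon^{k_w-k_2}\ur(u_2^{-1}),\qquad u_i\in\I^\times,\]
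and $\xi_1,\xi_2$ are those of the plus part. At classical points the complex absolute values of $u_1$ and $u_2$ are $p^{k_w+k_2+1}$ and $p^{k_w-k_2}$, by the Ramanujan conjecture \cite{Bla}.

Let $\mathbb X$ be the dual Selmer group of $\mathbb V$ over $\I\hot\Lambda$, with no condition at $S$. For every $w$,
\begin{equation}\label{E:control}
(\mathbb X\ot_{\I,w}\cO)[1/p]\simeq X^S(V_w)[1/p].
\end{equation}
Indeed, the failure of control is bounded by quotients of $H^0(\cG,\cA)$ and $H^0(G_p,\cA/\cA^+)$, with $\cA$ formed from $\mathbb V$. Both are killed by $\det(\gamma-1\mid\mathbb V)$, where $\gamma\in\ker\epsilon$ lifts Frobenius at $p$. This element of $\I$ is non-zero at $w=0$, so after shrinking it is a unit in $\I[1/p]$.

\subsection{Lifts to genus $2d$}
For classical $w$, put $\Pi_w=\As^+(\pi_w)\ot\chi^{-1}$. It is cuspidal on $\GL_4(\A)$ by \cite[Appendix, Theorem B]{Kri}, because $V_w$ is irreducible. It is self-dual with central character $\chi_F\ne1$, hence of orthogonal type.

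\begin{prop}\label{P:lift}
Let $w_1,\dots,w_d$ be classical points with $k_{w_i}-k_{w_{i+1}}>2k_2+1$. There is an ordinary cuspidal representation $\sigma$ of $\Sp_{4d}(\A)$, unramified outside $S$, whose transfer is
\[\Pi_{w_1}\boxplus\dots\boxplus\Pi_{w_d}\boxplus\chi_F^d.\]
If $d=1$, then $\sigma$ has non-zero $K(M)$-invariants for a level $M$ independent of $w_1$.
\end{prop}
For $d=1$ these are Yoshida lifts, of weight $(k_w+k_2+2,k_w-k_2+2)$ as in \cite{HN}.
\begin{proof}
The parameter is generic. Its component group is generated by the elements $s_i$ which act by $-1$ on the $i$-th summand and trivially on the others. By \cite[Theorem 1.5.2]{Art}, a tensor product of members of the local packets occurs in the discrete spectrum if the product of their characters is trivial on each $s_i$. At a finite place, every character of the local component group occurs \cite[Theorem 1.5.1]{Art}.

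At $\infty$ we choose the holomorphic discrete series. List the two-dimensional summands of the archimedean parameter by decreasing weight. The character of this representation takes alternating values on them \cite[\S9]{CR}. The two weights of $\Pi_{w_i}$ are adjacent in the list, so the value on each $s_i$ is $-1$.

At $\ell_0$, the Satake parameter of $\Pi_{w_i}$ is an element of ${\rm O}_4(\C)$ of determinant $-1$. So it has the eigenvalue $1$ with odd multiplicity. We choose the member whose character is the determinant on the Frobenius invariants of the parameter. Its value on each $s_i$ is again $-1$. Elsewhere we choose the trivial character, which gives the spherical member outside $S$.

The resulting $\sigma$ is automorphic, and it is cuspidal because $\sigma_\infty$ is tempered. It is ordinary by \S\ref{SS:fam} and because $\chi_F(p)=1$.

For $d=1$, the local parameters at $S$ have bounded ramification. The parameter of the supercuspidal support has the same restriction to inertia \cite{Moe}. So the $\sigma_\ell$ lie in finitely many Bernstein components, which gives a uniform level.
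\end{proof}

\subsection{Proof of Theorem A}
Fix a point $P_0$. We show that
\begin{equation}\label{E:goal}
\ord_{P_0}L_p^S(\As^+(\pi))\le\len_{P_0}X^S(V).
\end{equation}
This suffices. Indeed, the kernel of $X^S(V)\to X(V)$ is a quotient of a sum of local modules whose characteristic ideals in $\Lambda[1/p]$ are the omitted Euler factors (cf.\ \cite[Proposition 2.4]{GV}).

By \eqref{E:control} and the compatibility of Fitting ideals with base change, it is enough to prove that $\ord_{P_0}\bL(0)\le\ord_{P_0}\Phi(0)$ for every $\Phi\in\Fitt(\mathbb X)$ with $\Phi(0)\ne0$. The localization of $\I\hot\Lambda$ at $(w,P_0)$ is regular of dimension two. So it is enough to prove that
\begin{equation}\label{E:div}
\ord_\fP\bL\le\ord_\fP\Phi
\end{equation}
for each of its height one primes $\fP$. For $\fP=(w)$ both sides vanish.

Let $\fP\ne(w)$, and let $\mathcal D$ be its zero locus in a small bidisc around $(0,P_0)$. This curve is finite and generically \'etale over a disc around $w=0$. So for any given non-zero function, its order along $\fP$ equals the order at $P$ of its specialization at $w$, for all but finitely many $(w,P)\in\mathcal D$. By \eqref{E:control} we obtain
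\begin{equation}\label{E:gen}
\len_PX^S(V_w)\le\ord_\fP\Phi\quad\text{for almost all }(w,P)\in\mathcal D.
\end{equation}

\emph{Case (i): $\fP=(P_0)$ and $s=s(P_0)\in\Z_{>0}$.} For classical $w$ with $k_w$ large, $P_0=z^s\nu^{-1}$ lies in the interpolation range $1-(k_w-k_2)\le s\le k_w-k_2$ of \cite[Theorem C]{GLZ1}. The value there is a non-zero multiple of $L^S(s,\As^+(\pi_w)\ot\nu)$, multiplied, if $\nu=1$, by factors $1-p^{s-1}/\alpha$ and $1-\alpha/p^s$ for Satake parameters $\alpha$ at $p$. These factors are non-zero because $|\ord_p\alpha|$ is large. The $L$-value is non-zero by the theorem of Jacquet and Shalika, since $s\ge1$. So $\ord_\fP\bL=0$.

\emph{Case (ii): $\fP=(P_0)$ and $s(P_0)\notin\Z_{>0}$.} Choose $w_1,\dots,w_d$ as in Proposition \ref{P:lift}, avoiding the finitely many exceptions above. For the resulting $\sigma$ we have
\[L_p^S(\sigma\ot\chi)=L_p^S(\chi\chi_F^d)\prod_{i=1}^d\bL(w_i),\qquad\rho_\sigma\ot\chi=\chi\chi_F^d\oplus\bigoplus_{i=1}^dV_{w_i}.\]
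Theorem C and \eqref{E:gen} give
\[d\cdot\ord_\fP\bL\le d\cdot\ord_\fP\Phi+\len_{P_0}X^S(\chi\chi_F^d)+c(P_0).\]
The last two terms are bounded independently of $d$. Dividing by $d$ and letting $d\to\infty$ gives \eqref{E:div}.

\emph{Case (iii): $\fP\ne(P_0)$.} Now both projections of $\mathcal D$ have finite fibres. Let $M$ be the uniform level of Proposition \ref{P:lift}. Let $\mathbb S$ be the finite free $\I$-module of ordinary cuspidal families of genus two, level $M$ and weight $(k_w+k_2+2,k_w-k_2+2)$ \cite{Hid}. The representation $(\mathbb V\ot\chi^{-1})\oplus\chi_F$ and the units $u_1,u_2$ define an $\I$-valued system of Hecke eigenvalues.

By Proposition \ref{P:lift}, the largest quotient of $\mathbb S$ with these eigenvalues is supported at infinitely many $w$. So it has positive rank, and there is a non-zero map $\boldsymbol\lambda:\mathbb S\to\I$ with these eigenvalues. Composed with the ordinary projector, it specializes to an eigenfunctional $\lambda_w$ for all but finitely many $w$.

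The construction of \S\ref{SS:pull} for $N=0$, with $\phi_0$ valued in $\I\hot\Lambda$, gives an ideal $\fa\subset\I\hot\Lambda$ specializing to $\fa(\lambda_w)$. For classical $w$, Proposition \ref{P:Liu} shows that $\bL(w)$ divides $\fa(\lambda_w)$. The curve $\mathcal D$ has points above infinitely many classical $w$. Hence
\[\ord_\fP\bL\le\ord_\fP\fa.\]

The set $\mathcal D(\overline\Q_p)$ is uncountable, and each of the following conditions excludes only countably many of its points $(w,P)$:
\begin{itemize}
\item $s(P)\notin\Z_{>0}$, $c(P)=0$ and $X^S(\chi\chi_F)_P=0$;
\item $\lambda_w\ne0$, and none of $u_1,u_2,u_1u_2^{\pm1}$ is a root of unity at $w$;
\item the inequality \eqref{E:gen} holds.
\end{itemize}
At a point satisfying all of them, apply Theorem \ref{T:main} to $\lambda_w$ and $\rho=(V_w\ot\chi^{-1})\oplus\chi_F$. We get
\[\ord_\fP\fa\le\ord_P\fa(\lambda_w)\le\len_PX^S(V_w)\le\ord_\fP\Phi.\]
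This proves \eqref{E:div} in the last case, and with it \eqref{E:goal} and Theorem A.\qed

\section{The non-vanishing of the Eisenstein family}\label{S:nonvan}
It remains to prove Proposition \ref{P:nonvan}. We specialize at $P$ throughout, so that $\kappa$ takes values in $\cO^\times$. A bar denotes reduction modulo $\varpi$.

\subsection{Theta series on the Igusa tower}
Let $4\mid m$. For a Schwartz function $\varphi$ on ${\rm M}_{n,2m}(\Q_S)$ and a continuous function $\phi$ on ${\rm M}_{n,2m}(\Z_p)$, both with values in $\cO$, put
\[\Theta(\varphi,\phi)=\sum_{x\in{\rm M}_{n,2m}(\Z[1/S])}\varphi(x)\phi(x)\,q^{x\,\tp x/2}.\]
This lies in $\cV_n$, at a level depending only on $\varphi$, and
\begin{equation}\label{E:theta}
\Theta(\varphi,\phi)|\gamma=\det(\gamma)^m\,\Theta(\varphi,\phi(\gamma\,\cdot)).
\end{equation}
To see this, take the classical theta series of genus $n+2m$ and weight $m$ obtained by summing $\varphi(x)$ over the matrices $\binom xy$ with $y\in1_{2m}+4{\rm M}_{2m}(\Z)$. Twist by $\phi$ and restrict, using (V3) and (V4). The coefficient at $T=\frac121_{2m}$ is $\Theta(\varphi,\phi)$, because $y\,\tp y=1$ forces $y=1$.

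Fix a sufficiently divisible level $M'$, and put $\overline\cV=\cV_n(M')/\varpi$. Let $R_0\subset\overline\cV$ be the coordinate ring of the ordinary locus of the minimal compactification, which is affine. By (V1), $\overline\cV$ is a domain, and its fraction field is Galois over that of $R_0$ with group $\GL_n(\Z_p)$. For $r\ge1$, let $R_r\subset\overline\cV$ be the subring fixed by $B$ and by $1+p^r{\rm M}_n(\Z_p)$. It is finite over $R_0$.

Put $m_1=4n(p-1)$. For $m_1\mid m$, let $\cR_m$ consist of the elements of $\cV_n(M')$ that are $\overline\Q_p$-linear combinations of series $\Theta(\varphi,\phi)$ with $2m$ columns and with $\phi$ left $B$-invariant. Then $\cR_m\cR_{m'}\subset\cR_{m+m'}$.

\begin{lm}\label{L:dense}
For each $r$ there is a non-zero $c\in R_0$ such that every element of $cR_r$ lifts to $\cR_m$ for all sufficiently large multiples $m$ of $m_1$.
\end{lm}
\begin{proof}
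By Igusa's theorem \cite{Igu}, the ring of modular forms for $\Gamma(M'^2,2M'^2)$ is the normalization of the ring generated by products of two theta constants with characteristics in $M'^{-1}\Z$. A product of $2m$ such constants is a series $\Theta(\varphi,1)$.

Choose a non-zero form $c_0$ in the conductor of this normalization. Replacing it by a power of the product of its translates, and rescaling, we may assume that it has level one, weight divisible by $m_1$, and non-zero reduction. Then $c_0$ times any integral scalar form of level $M'$ and weight divisible by $m_1$ lies in some $\cR_m$. The Hodge bundle is ample on the minimal compactification, and the Hasse invariant has $q$-expansion $1$. So each element of $R_0$ lifts to a scalar form in every sufficiently large weight divisible by $p-1$. Hence the elements of $\bar c_0R_0$ have the required lifting property.

Now take $2m_1$ columns and $x_0=(1_n\ 0)$. Let $\varphi$ be the characteristic function of $x_0+4{\rm M}_{n,2m_1}(\Z_S)$. For locally constant left $B$-invariant $\phi$, put $\Theta_\phi=\Theta(\varphi,\phi)\in\cR_{m_1}$. By \eqref{E:theta}, the coefficient of $\overline\Theta_\phi|\gamma$ at $\frac121_n$ is $\bar\phi(\gamma x_0)$. So if $\gamma$ fixes every $\overline\Theta_\phi$, then $\gamma x_0\in Bx_0$, that is, $\gamma\in B$.

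By Galois theory, $R_r$ is contained in ${\rm Frac}(R_0)[\overline\Theta_{\phi_1},\dots,\overline\Theta_{\phi_j}]$ for finitely many $\phi_i$. As $R_r$ is finite over $R_0$, some non-zero $c_1\in R_0$ multiplies it into $R_0[\overline\Theta_{\phi_1},\dots,\overline\Theta_{\phi_j}]$. Take $c=\bar c_0c_1$.
\end{proof}

\subsection{The Cartier operator}
The next lemma is a form of the strong $F$-regularity of regular rings, due to Hochster and Huneke \cite{HH}.

\begin{lm}\label{L:Cartier}
Let $G,\cF\in\overline\cV$ be non-zero and fixed by $1+p^r{\rm M}_n(\Z_p)$. Suppose that $B$ acts on both by the same character and that $\cF$ is cuspidal. Then $U_n^a(GH)=\cF$ for some $H\in R_r$ and $a\ge1$.
\end{lm}
\begin{proof}
Let $B_1\subset B$ be the subgroup whose diagonal entries are $\equiv1\bmod p$. Let $R'\subset\overline\cV$ be the subring fixed by $B_1$ and $1+p^r{\rm M}_n(\Z_p)$. It contains $G$ and $\cF$. Since $\cF$ vanishes on the boundary, $A=R'[1/\cF]$ is the coordinate ring of a smooth connected affine variety.

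By the Kodaira--Spencer isomorphism, $\omega=\bigwedge_{i\le j}dq_{ij}/q_{ij}$ is a nowhere vanishing volume form on this variety. Use it to view the Cartier operator as a map $C:A\to A$. Then
\[C(x^py)=x\,C(y),\qquad C\Bigl(\sum a_\beta q^\beta\Bigr)=\sum a_{p\beta}^{1/p}q^\beta.\]
By \eqref{E:U}, $C^{2a}=U_n^a$ on $R'$ when $a$ is sufficiently divisible. By duality for the Frobenius morphism, every $p^{-j}$-linear map $A\to A$ has the form $x\mapsto C^j(xy)$ for some $y\in A$.

The ideals $C^j(GA)$ increase with $j$, because $C^{j+1}(G^py^p)=C^j(Gy)$. Suppose that they all lie in a maximal ideal $\mathfrak m$. Since $A$ is projective over its subring of $p^j$-th powers, $G$ then lies in the ideal generated by the $p^j$-th powers of elements of $\mathfrak m$, for every $j$. This forces $G=0$. Hence $C^j(Gy)=1$ for some $j$ and some $y\in A$.

For $i$ large, $H=y\,\cF^{p^{i+j}}$ lies in $R'$, and
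\[C^{i+j}(GH)=C^i(\cF^{p^i})=\cF.\]
Choose $i$ with $i+j=2a$ and $a$ sufficiently divisible. The group $B/B_1$ has order prime to $p$ and commutes with $U_n$. Averaging $H$ over it gives an element of $R_r$ with the same property.
\end{proof}

\subsection{Proof of Proposition \ref{P:nonvan}}
By Lemma \ref{L:p}(1), it suffices to find $N$, $f_\Psi\in I_h^\circ$, $\phi\in\cC_g$ and $T$ with $\lambda(R_T(f_\Psi,\phi))\ne0$ at $P$.

Let $m$ be a positive multiple of $m_1$. Put $g=8n+2m$ and $T_0=\frac121_g$. Write $x\in{\rm M}_{n,g}$ as $(x_1\ x_2)$, with $8n$ and $2m$ columns, and let $x'$ consist of the first $n$ columns. Let $\Psi_1$ be the characteristic function of $2\Sym_n(\Z_S)$. Put
\[\varphi_1(x_1)=\psi_S(-M^{-1}\tr x')\quad\text{on }{\rm M}_{n,8n}(\Z_S),\]
extended by zero. For an arbitrary Schwartz function $\varphi_2$, define $\Psi$ by
\[\widehat\Psi([\beta,x,T])=\widehat\Psi_1(\beta-\tfrac12x\,\tp x)\,\varphi_1(x_1)\,\varphi_2(x_2)\,\mathbf 1_{T_0+\Sym_g(\Z_S)}(T).\]

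We check that $f_\Psi\in I_h^\circ$. Let $y$ lie in the support of $\Psi$, with upper left block $y_1$, and let $y'$ consist of the first $n$ columns of its off-diagonal block. Fourier inversion in $\beta$ shows that $y_1\in2\Sym_n(\Z_S)$, and produces the factor $\psi_S(\frac12\tr(y_1x\,\tp x))$. This factor does not depend on $x_1\in{\rm M}_{n,8n}(\Z_S)$. Integration over $x'$ then forces $y'\in M^{-1}1_n+{\rm M}_n(\Z_S)$. So $y'$ is invertible at every $\ell\in S$, as required.

Let $\phi(x)=\phi_0(x_1)\phi_2(x_2)$, with $\phi_2$ continuous and left $B$-invariant. Then $\phi\in\cC_g$. The form $[\beta,x,T_0]$ is equivalent to $(\beta-\frac12x\,\tp x)\oplus T_0$ under $\SL_h(\Z[1/S])$. So Proposition \ref{P:Siegel}(2) gives, up to a unit,
\begin{equation}\label{E:prod}
R_{T_0}(f_\Psi,\phi)=G_m\cdot\Theta(\varphi_2,\phi_2),\qquad G_m=\bE_n(f_{\Psi_1})(\kappa z^{-4n-m})\cdot\Theta(\varphi_1,\phi_0).
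\end{equation}
Here the first factor of $G_m$ is the Siegel family of genus $n$ evaluated at the indicated weight.

That family is non-zero, by \eqref{E:coef} with $\beta=1_n$. The coefficient of $\Theta(\varphi_1,\phi_0)$ at $\frac121_n$ comes only from $x_1=(\diag(\pm1)\ 0)$. It equals $\prod_{i=1}^n(\zeta\pm\zeta^{-1})$ for a primitive $M$-th root of unity $\zeta$, and is non-zero since $8\mid M$. So $G_{m_0}\ne0$ for some $m_0$. Rescale all the $G_m$ by one constant so that $G_{m_0}$ is integral with non-zero reduction $\overline G$. If $m$ is $p$-adically close to $m_0$, then $G_m$ is integral with the same reduction.

Choose a sufficiently divisible level $M'$, a multiple of $M$, at which all the $G_m$ are defined. Rescale $\lambda$ so that it maps $\cS_\tau(M')$ onto $\cO$, and choose $\cF\in\cS_\tau(M')$ with $\lambda(\cF)=1$. The group $B$ acts on $\overline G$ and on $\overline\cF$ through $\bar\tau$, and both are fixed by $1+p^r{\rm M}_n(\Z_p)$ for some $r$. Take $c$ from Lemma \ref{L:dense}. By Lemma \ref{L:Cartier}, applied to $c\,\overline G$, there are $H_0\in R_r$ and $a\ge1$ with
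\[U_n^a(\overline G\cdot cH_0)=\overline\cF.\]
By Lemma \ref{L:dense}, $cH_0$ lifts to some $H\in\cR_m$, with $m$ large and $p$-adically close to $m_0$.

By \eqref{E:prod}, $G_mH$ is a linear combination of forms $R_{T_0}(f_\Psi,\phi)$. In particular it lies in $\cS_\tau(M')$. Since $U_n^a(G_mH)\equiv\cF\bmod\varpi$, we get
\[(u_1\cdots u_n)^a\,\lambda(G_mH)\equiv1\pmod\varpi.\]
So $\lambda(R_{T_0}(f_\Psi,\phi))\ne0$ for one of these forms. This proves the proposition, with $N=7n+2m$.\qed

\end{document}
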